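\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\walls}{\mathbf{W}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dev}{dev}

\title{Divisible convex sets are dense}
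\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $n\ge2$, every properly convex domain in real projective $n$-space is a Hausdorff limit of strictly convex divisible domains. The dividing groups can be taken to be cubulated hyperbolic subgroups of $\SL(n+1,\Z[\sqrt2])$ which are Zariski-dense and projective Anosov in $\SL(n+1,\R)$. To construct them, we show how to bend arithmetic hyperbolic manifolds along hypersurfaces that cross at arbitrary angles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anosov representations are plentiful when the size of the matrices is allowed to grow. Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} proved that every \emph{cubulated} hyperbolic group, meaning one with a proper cocompact action on a $\mathrm{CAT}(0)$ cube complex, has such a representation. Their representations preserve convex domains in projective space, but the dimension of the domain is not controlled, and the group typically occupies only a thin part of it.

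At the opposite extreme are the groups which act cocompactly on the whole domain. A domain $\Omega\subset\PP(\R^{n+1})$ is \emph{properly convex} if it is a nonempty bounded convex open subset of some affine chart, and \emph{strictly convex} if moreover its boundary contains no segment. A discrete subgroup $\Gamma<\SL(n+1,\R)$ \emph{divides} $\Omega$ if it preserves $\Omega$ with compact quotient, and $\Omega$ is then called \emph{divisible}. Groups dividing strictly convex domains are among the basic examples of Anosov groups \cite{Ben04,GW}. They are hard to construct, since there are no spare dimensions in which to work.

\subsection{Divisible convex sets}

The ellipsoid is divided by the uniform lattices of $\mathrm{SO}(n,1)$. Kac and Vinberg \cite{KV} found the first other strictly convex examples, and the examples in dimension two were parametrized by Goldman \cite{Gol}. In low dimensions there are further constructions, using Coxeter groups or deformations of particular hyperbolic manifolds; see for instance \cite{Ben06a,Ben06b,CLTh,BDL,CLM}.

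Only a few constructions of non-symmetric divisible domains work in all dimensions. Johnson and Millson \cite{JM} bend a hyperbolic manifold along totally geodesic hypersurfaces, and the result is convex by a theorem of Koszul \cite{Kos}. Kapovich \cite{Kap} puts convex projective structures on some Gromov--Thurston manifolds \cite{GT}. Blayac and Viaggi \cite{BV} construct examples which are not strictly convex. In these constructions the bending hypersurfaces are disjoint, or meet in very special patterns, such as those preserved by a dihedral group.

This scarcity might suggest that divisibility constrains the shape of a convex domain, at least in high dimensions.

\begin{question}\label{q:main}
Which properly convex domains can be approximated by divisible ones?
\end{question}

We know of no earlier answer in any dimension $n\ge3$. We show that there is no constraint at all. Convergence of domains will always mean Hausdorff convergence of their closures.

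\begin{thm}\label{thm:dense}
Let $n\ge2$, and let $\Omega\subset\PP(\R^{n+1})$ be any properly convex domain. Then $\Omega$ is the limit of a sequence of strictly convex divisible domains $\Omega_j$.

Moreover, $\Omega_j$ can be chosen to be divided by a torsion-free subgroup of $\SL(n+1,\Z[\sqrt2])$ which is hyperbolic, cubulated, Zariski-dense in $\SL(n+1,\R)$, and projective Anosov.
\end{thm}

Here a finitely generated subgroup is \emph{projective Anosov} if the ratio of the two largest singular values of its elements grows uniformly exponentially with word length. The limit set of the group dividing $\Omega_j$ is $\partial\Omega_j$. So every closed convex hypersurface in $\R^n$ is a limit of limit sets of Anosov subgroups of $\SL(n+1,\R)$.

Theorem~\ref{thm:dense} follows from a more precise statement. Put $\cO=\Z[\sqrt2]$. A quadratic form on $\R^{n+1}$ is \emph{admissible} if its symmetric matrix has entries in $\cO$, it has signature $(n,1)$, and its Galois conjugate is positive definite.

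\begin{thm}\label{thm:bending}
Let $q_\emptyset$ be an admissible form, let $C$ be one of the two components of $\{q_\emptyset<0\}$, and let $\ell_1,\dots,\ell_k$ be nonzero linear forms with coefficients in $\cO$. Put
\[
F_\infty=q_\emptyset+\sum_{i=1}^k\max(\ell_i,0)^2,
\]
and suppose that the projectivization $\Omega_\infty$ of $\{x\in C:F_\infty(x)<0\}$ is nonempty. Then for every sufficiently large integer $N$ there is a strictly convex domain $\Omega_N$, divided by a cubulated subgroup $\Gamma_N$ of the principal congruence subgroup of level $N$ in $\SL(n+1,\cO)$, such that $\Omega_N\to\Omega_\infty$ as $N\to\infty$.
\end{thm}

Nothing is assumed about the angles between the hyperplanes $\ker\ell_i$, about their pattern of intersections, or about the size of the $\ell_i$. When the $\ell_i$ are large, $\Omega_\infty$ is close to the region which they cut out of the ellipsoid, and this region can be any rational polytope.

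\subsection{Proof idea}

Projective bending along a hyperplane $\ker m$ replaces the ellipsoid $\{q<0\}$, on one side of the hyperplane, by an ellipsoid $\{q+tm^2<0\}$. If two hyperplanes cross at an angle other than $\pi/2$, the corresponding bending transformations do not commute. This is the usual obstacle to bending a lattice along both.

On the other hand, the operations of adding $m^2$ and $(m')^2$ to a quadratic form always commute. We therefore put the four forms
\[
q,\qquad q+m^2,\qquad q+(m')^2,\qquad q+m^2+(m')^2
\]
on the four quadrants, and give up on deforming a single lattice. Each form defines its own arithmetic hyperbolic manifold. We cut all of these manifolds along hypersurfaces, and glue each side of a hypersurface to the opposite side of the matching hypersurface in a neighboring manifold. The hyperbolic angles at a crossing need not add up to $2\pi$, but the projective structures fit together exactly.

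For this to make sense, matching hypersurfaces must be crossed by the other hypersurfaces in the same pattern. We arrange this by imposing congruence conditions modulo $N$ on the quadratic and linear forms at once (Section~\ref{sec:states}). The outcome is a closed projective manifold, whose cone carries a $C^1$ piecewise quadratic function (Section~\ref{sec:manifold}). We use that function to prove convexity and to locate the domain (Section~\ref{sec:convex}). For large $N$, a straight line crosses the hypersurfaces rarely, and this gives strict convexity (Section~\ref{sec:strict}).

Several of the ingredients have a history. Gluing pieces of different arithmetic manifolds is due to Gromov and Piatetski-Shapiro \cite{GPS}. Kapovich \cite{Kap} used projective bending to absorb a hyperbolic cone angle. Our control of intersections by congruences follows Millson \cite{Mil} and Millson--Raghunathan \cite{MR}. The convexity argument is a piecewise smooth version of Koszul's criterion \cite{Kos}; see also \cite{CLTi}.

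\subsection{Examples and applications}

Theorem~\ref{thm:dense} says that a closed condition satisfied by all strictly convex divisible domains is satisfied by all properly convex domains. In particular, closed manifolds display every possible local Hilbert geometry, up to a small error. One manifold is enough to see all of them.

\begin{cor}\label{cor:universal}
Fix $n\ge2$, $R>0$ and $\eps>0$. There is a closed strictly convex projective $n$-manifold $M$ with the following property. For every properly convex domain $\Omega\subset\PP(\R^{n+1})$ and every $p\in\Omega$, the Hilbert ball $B_\Omega(p,R)$ embeds projectively in $M$, by a map which changes the Hilbert length of each tangent vector by a factor between $(1+\eps)^{-1}$ and $1+\eps$.
\end{cor}

For example, every $n$-dimensional normed space occurs, up to this error, as a tangent space of $M$: take $\Omega$ to be its unit ball and $p$ the origin.

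When $n=3$, geometrization implies that our manifolds admit hyperbolic structures. Thus convex projective structures on closed hyperbolic $3$-manifolds already approximate every three-dimensional convex body.

\subsection{Further questions}

For $n\ge4$, we do not determine whether the groups $\Gamma_N$ are quasi-isometric to $\HH^n$. We expect that they usually are not. Since our groups are cubulated, the construction does not decide whether a group dividing a strictly convex domain can contain an infinite subgroup with property~(T). Finally, we use $\sqrt2$ to make the arithmetic pieces compact, and we do not know whether Theorem~\ref{thm:dense} holds with $\SL(n+1,\Z)$ in all dimensions.

\section{Convex domains and quadratic forms}\label{sec:prelim}

Throughout, $n\ge2$ and $V=\R^{n+1}$.

\subsection{Properly convex domains}

A properly convex domain carries its Hilbert metric. This is a projectively invariant Finsler metric, for which straight segments are geodesics. The Finsler norm depends continuously on the domain and the point. We will use the following two results.

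\begin{thm}[Benz\'ecri \cite{Benz}]\label{thm:benzecri}
The group $\PGL(n+1,\R)$ acts cocompactly on the space of pairs $(\Omega,p)$, where $\Omega$ is properly convex and $p\in\Omega$.
\end{thm}

\begin{thm}[Benoist \cite{Ben00,Ben04}, Guichard--Wienhard \cite{GW}]\label{thm:benoist}
Suppose that a torsion-free group $\Gamma<\SL(n+1,\R)$ divides a strictly convex domain $\Omega$. Then $\Gamma$ is hyperbolic and projective Anosov. If $\Omega$ is not an ellipsoid, then $\Gamma$ is Zariski-dense in $\SL(n+1,\R)$.
\end{thm}

\subsection{Lorentzian forms}

We use the same letter for a quadratic form, its bilinear form and its matrix. If $q$ is nondegenerate, $q^*$ is the dual form on $V^*$, with matrix $q^{-1}$. For $m,y\in V^*$ and $\eps=\pm1$ we have the standard identities
\begin{align}
\det(q+\eps m^2)&=\det(q)\,\bigl(1+\eps q^*(m)\bigr),\label{eq:det}\\
(q+\eps m^2)^*(y)&=q^*(y)-\frac{\eps\,q^*(m,y)^2}{1+\eps q^*(m)},\label{eq:dual}
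\end{align}
the second holding whenever $q+\eps m^2$ is nondegenerate.

Now let $q$ have signature $(n,1)$, and put $C_q=\{x\in V:q(x)<0\}$. The quotient $C_q/\R_{>0}$ consists of two copies of $\HH^n$. For $x\in C_q$, changing the sign of $q$ on the line $\R x$ gives a Euclidean norm
\[
|v|_{q,x}^2=q(v)-\frac{2q(x,v)^2}{q(x)} .
\]
We use the same notation for the induced norms on $V^*$ and on exterior powers of $V$.

\begin{lem}\label{lem:lorentz}
Let $x\in C_q$.
\begin{enumerate}[label=(\alph*)]
\item For $y\in V^*$ we have $|q^*(y)|\le|y|^2_{q,x}$. If $y(x)=0$, then $q^*(y)=|y|_{q,x}^2$. A nonzero $y$ vanishes somewhere on $C_q$ if and only if $q^*(y)>0$.
\item If $x'$ lies in the same component of $C_q$ at hyperbolic distance $L$ from $x$, then $|\cdot|_{q,x'}\le e^L|\cdot|_{q,x}$ on $V$ and on $V^*$.
\item If $x$ lies in the span of $v_1,\dots,v_r$, then $|v_1\wedge\dots\wedge v_r|^2_{q,x}=-\det\bigl(q(v_a,v_b)\bigr)$.
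\item Let $x(t)$ move in $C_q$ with constant velocity $v$, and put $\varphi(t)=\sqrt{-q(x(t))}$. Then
\[
(-\log\varphi)''=\frac{|v|^2_{q,x(t)}}{\varphi^2},\qquad
-\frac{\varphi''}{\varphi}=\frac{|x(t)\wedge v|^2_{q,x(t)}}{\varphi^4}.
\]
The second quantity is the square of the hyperbolic speed of $x(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) and (c), use the $q$-orthogonal decomposition $V=\R x\oplus x^\perp$. For (b), the hyperbolic translation taking the ray of $x$ to that of $x'$ has singular values $e^L,1,\dots,1,e^{-L}$ with respect to $|\cdot|_{q,x}$. For (d), differentiating $\varphi^2=-q(x)$ twice gives
\[
\varphi\varphi'=-q(x,v),\qquad -\varphi^3\varphi''=q(x,v)^2-q(x)q(v).
\]
Both formulas follow, using (c). The hyperbolic metric is $(q(x,v)^2-q(x)q(v))/q(x)^2$.
\end{proof}

\subsection{Arithmetic}

Let $\tau$ be the Galois conjugation $\sqrt2\mapsto-\sqrt2$, applied to matrices entry by entry. We call a matrix or a linear form \emph{integral} if its entries lie in $\cO$. Every nonzero $a\in\cO$ satisfies $|a\,a^\tau|\ge1$. We will use two consequences. A set of integral objects which is bounded, and whose set of conjugates is also bounded, is finite. And if $a\in N\cO$ satisfies $|a|<N$ and $|a^\tau|<N$, then $a=0$.

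\begin{thm}[Borel--Harish-Chandra \cite{BHC}, Mostow--Tamagawa \cite{MT}]\label{thm:arith}
The admissible forms with a given determinant lie in finitely many $\SL(n+1,\cO)$-orbits. The stabilizer in $\SL(n+1,\cO)$ of an admissible form $q$ acts properly and cocompactly on $C_q/\R_{>0}$.
\end{thm}

\section{States and walls}\label{sec:states}

Until the end of Section~\ref{sec:cubulation}, fix $q_\emptyset$, $C$ and $\ell_1,\dots,\ell_k$ as in Theorem~\ref{thm:bending}. We refer to the indices $1,\dots,k$ as \emph{colors}. For a set $S$ of colors, put
\[
q_S=q_\emptyset+\sum_{i\in S}\ell_i^2 .
\]
The form $q_S^\tau$ is positive definite, and $q_S$ is positive definite on a hyperplane. Hence $q_S$ is admissible if and only if it takes a negative value. Let $\cS$ be the collection of sets $S$ for which this happens.

Put $\eps_i(S)=1$ if $i\notin S$, and $\eps_i(S)=-1$ if $i\in S$. Writing $S\sd i$ for the symmetric difference of $S$ and $\{i\}$, we have $q_{S\sd i}=q_S+\eps_i(S)\ell_i^2$.

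\subsection{Crossing a wall}

Let $N\ge3$ be an integer.

\begin{definition}
A \emph{state} is a pair $a=(q,S)$, where $S\in\cS$ and $q$ is an admissible form with
\[
q\equiv q_S \pmod N,\qquad \det q=\det q_S .
\]
A \emph{wall} of $a$ is a pair $w=(i,m)$, where $i$ is a color and $m$ is an integral linear form with
\[
m\equiv\ell_i\pmod N,\qquad q^*(m)=q_S^*(\ell_i)>0 .
\]
The wall \emph{passes through} $x\in C_q$ if $m(x)=0$. We write $\walls(a,x)$ for the set of walls of $a$ through $x$.
\end{definition}

\begin{lem}\label{lem:cross}
Let $w=(i,m)$ be a wall of a state $a=(q,S)$. Then
\[
a^w:=\bigl(q+\eps_i(S)m^2,\ S\sd i\bigr)
\]
is a state, $w$ is a wall of $a^w$, and $(a^w)^w=a$.
\end{lem}

\begin{proof}
Put $q'=q+\eps_i(S)m^2$. Since $q_S^*(\ell_i)>0$, the form $q_S$ takes a negative value on $\ker\ell_i$. So does $q_{S\sd i}$, and hence $S\sd i\in\cS$. Clearly $q'\equiv q_{S\sd i}\pmod N$, and $\det q'=\det q_{S\sd i}$ by \eqref{eq:det}.

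In particular $\det q'<0<(\det q')^\tau$. The form $q'$ agrees with $q$ on $\ker m$, where it has signature $(n-1,1)$. The form $(q')^\tau$ agrees with $q^\tau$ on $\ker m^\tau$, where it is positive definite. Together with the signs of the determinants, this shows that $q'$ is admissible.

Finally, \eqref{eq:dual} gives $(q')^*(m)=q^*_{S\sd i}(\ell_i)$. This number is positive because $\ker m$ meets $C_{q'}$. The identity $(a^w)^w=a$ is immediate.
\end{proof}

For an admissible form $q$ and an integral linear form $y$, put $|y|_{q,\tau}=(q^*(y)^\tau)^{1/2}$. This is the Euclidean norm of $y^\tau$ with respect to $q^\tau$.

\begin{lem}\label{lem:estimates}
There are constants $B,c>0$ and $\kappa\ge1$, independent of $N$, such that the following hold for every state $a=(q,S)$ and every $x\in C_q$.
\begin{enumerate}[label=(\arabic*)]
\item If $(i,m)\in\walls(a,x)$, then $|m|_{q,x}\le B$ and $|m|_{q,\tau}\le B$.
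\item If $w\in\walls(a,x)$ and $a^w=(q',S')$, then the norms $|\cdot|_{q,x}$ and $|\cdot|_{q',x}$ on $V$ or $V^*$ differ by a factor at most $\kappa$. So do $|\cdot|_{q,\tau}$ and $|\cdot|_{q',\tau}$.
\item Every nonzero integral linear form $y$ satisfies $|y|_{q,x}\,|y|_{q,\tau}\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The squares of the two norms are $q_S^*(\ell_i)$ and its conjugate. These range over a finite set independent of $N$.

(2) Write $q'=q+\eps m^2$. Since $m(x)=0$, we have $|v|^2_{q',x}=|v|^2_{q,x}+\eps m(v)^2$. So the ratio of the squared norms lies between $1$ and
\[
1+\eps q^*(m)=\det q_{S'}/\det q_S .
\]
The same argument applies to the conjugate forms.

(3) The number $\det(q)\,q^*(y)$ lies in $\cO$, and it is nonzero because $q^\tau$ is definite. By Lemma~\ref{lem:lorentz}(a),
\[
|y|^2_{q,x}\,|y|^2_{q,\tau}\ge|q^*(y)\,q^*(y)^\tau|\ge|\det q_S\cdot\det q_S^\tau|^{-1}. \qedhere
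\]
\end{proof}

By (1), only finitely many walls of a given state $(q,S)$ pass through a given compact subset of $C_q$.

\subsection{Walls through a common point}

The congruence conditions force intersecting walls to meet at prescribed angles.

\begin{lem}\label{lem:angles}
If $N$ is large enough, the following holds for every state $a=(q,S)$ and every $x\in C_q$. If $(i,m)$ and $(j,m')$ belong to $\walls(a,x)$, then
\[
q^*(m,m')=q_S^*(\ell_i,\ell_j).
\]
Moreover, $\walls(a,x)$ contains at most one wall of each color.
\end{lem}

\begin{proof}
The adjugate matrices of $q$ and $q_S$ are congruent modulo $N$, and their determinants are equal. Therefore
\[
\det(q_S)\,\bigl(q^*(m,m')-q_S^*(\ell_i,\ell_j)\bigr)\in N\cO .
\]
On linear forms vanishing at $x$, the form $q^*$ is the Euclidean inner product associated to $|\cdot|_{q,x}$. So Cauchy--Schwarz and Lemma~\ref{lem:estimates}(1) bound both $q^*(m,m')$ and its conjugate by $B^2$ in absolute value. The displayed number and its conjugate are thus bounded independently of $N$, $a$ and $x$. It follows that the number vanishes for large $N$.

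If $i=j$, we conclude that $q^*(m-m')=0$. As $q^\tau$ is definite, $m=m'$.
\end{proof}

From now on, $N$ is large enough for Lemma~\ref{lem:angles}. The next statement is what allows us to glue.

\begin{prop}\label{prop:coherent}
Let $a=(q,S)$ be a state, let $x\in C_q$, and let $w\in\walls(a,x)$. Then $x$ lies in the negative cone of $a^w$, and $\walls(a^w,x)=\walls(a,x)$.
\end{prop}

\begin{proof}
Write $w=(i,m)$, $\eps=\eps_i(S)$ and $q'=q+\eps m^2$. Then $q'(x)=q(x)<0$. If $(j,m')\in\walls(a,x)$, then \eqref{eq:dual} and Lemma~\ref{lem:angles} give
\[
(q')^*(m')=q_S^*(\ell_j)-\frac{\eps\,q_S^*(\ell_i,\ell_j)^2}{1+\eps q_S^*(\ell_i)}=q_{S\sd i}^*(\ell_j).
\]
This is positive, since $m'$ vanishes at $x\in C_{q'}$. So $(j,m')\in\walls(a^w,x)$. The reverse inclusion follows by symmetry.
\end{proof}

Consequently, we can cross any subset $J\subseteq\walls(a,x)$ of the walls through $x$, one after another. The walls in $J$ have distinct colors, so the result does not depend on the order. It is the state
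\[
a^J=\Bigl(q+\sum_{(i,m)\in J}\eps_i(S)\,m^2,\ \ S\sd\{\text{colors of }J\}\Bigr).
\]
We have $(a^J)^{J'}=a^{J\sd J'}$, and $a^J=a^{J'}$ only if $J=J'$.

\section{The bent manifold}\label{sec:manifold}

We now cut each cone $C_q$ along its walls and reglue the pieces crosswise. It is convenient to describe the result directly by charts.

\subsection{Construction}

Consider triples $(a,x,\delta)$, where $a=(q,S)$ is a state, $x\in C_q$, and $\delta$ is a function $\walls(a,x)\to\{\pm1\}$. For each wall through $x$, the sign $\delta$ records the side on which the state $a$ is to be used. If $J\subseteq\walls(a,x)$, let $\delta^J$ be obtained from $\delta$ by changing the signs on $J$.

\begin{definition}
Let $Y$ be the set of these triples modulo the equivalence relation
\[
(a,x,\delta)\sim(a^J,x,\delta^J),\qquad J\subseteq\walls(a,x).
\]
Define $\dev\colon Y\to V$ and $F\colon Y\to\R_{<0}$ by $\dev[a,x,\delta]=x$ and $F[a,x,\delta]=q(x)$.
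\end{definition}

Fix $p=[a,x,\delta]\in Y$, and put $\walls=\walls(a,x)$. By local finiteness, $x$ has a convex open neighborhood $U$ with the following properties for every $J\subseteq\walls$: the set $U$ lies in the negative cone of $a^J$, and each wall of $a^J$ through a point of $U$ belongs to $\walls$. For $y\in U$, put
\begin{align*}
J(y)&=\{w=(i,m)\in\walls:\delta(w)\,m(y)<0\},\\
Z(y)&=\{(i,m)\in\walls:m(y)=0\}.
\end{align*}
Proposition~\ref{prop:coherent} gives $\walls(a^{J(y)},y)=Z(y)$. We can therefore define a \emph{chart centered at $p$} by
\[
s_p\colon U\to Y,\qquad s_p(y)=\bigl[a^{J(y)},\,y,\,\delta|_{Z(y)}\bigr].
\]

\begin{lem}\label{lem:manifold}
The charts give $Y$ a Hausdorff topology for which $\dev$ is a local homeomorphism. In the chart $s_p$, with $a=(q,S)$,
\begin{equation}\label{eq:F}
F(s_p(y))=q(y)+\sum_{w=(i,m)\in\walls}\eps_i(S)\,\min\bigl(\delta(w)m(y),0\bigr)^2 .
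\end{equation}
In particular, $F$ is of class $C^1$.
\end{lem}

\begin{proof}
Replacing $(a,x,\delta)$ by $(a^I,x,\delta^I)$ changes the triple defining $s_p(y)$ by crossing the walls in $I\cap Z(y)$. So $s_p$ depends only on $p$. If $z$ is close to $y$, then $J(z)$ is the disjoint union of $J(y)$ and $J(z)\cap Z(y)$. This says that $s_p$ agrees near $y$ with the chart centered at $s_p(y)$. Hence the images of open sets under charts form a basis for a topology, and the charts are local inverses of $\dev$. Formula \eqref{eq:F} is immediate.

It remains to separate distinct points $p=[a,x,\delta]$ and $p'=[a',x,\delta']$ lying over the same $x$. Take charts centered at these points with a common domain $U$, and suppose that their images meet. Then the charts agree on a nonempty open set. This set contains a point $y$ on none of the finitely many walls involved, and there we have $a^{J(y)}=(a')^{J'(y)}$.

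It follows that $a'=a^I$ for some $I\subseteq\walls$, so we may change representatives and assume that $a'=a$. Then $J(y)=J'(y)$. Since no wall in $\walls$ passes through $y$, this forces $\delta=\delta'$, and so $p=p'$, a contradiction.
\end{proof}

\subsection{The group action}

Let $G$ be the principal congruence subgroup of level $N$ in $\SL(n+1,\cO)$. It is torsion-free by Minkowski's lemma, since $N\ge3$. It acts on states and walls by $q\mapsto q\circ g^{-1}$ and $m\mapsto m\circ g^{-1}$, preserving the sets $S$ and the colors. So $G$ acts on $Y$ by homeomorphisms, $\dev$ is equivariant, and $F$ is invariant. The group $\R_{>0}$ also acts on $Y$, by scaling $x$.

\begin{prop}\label{prop:compact}
The action of $G$ on $Y/\R_{>0}$ is properly discontinuous and cocompact.
\end{prop}

\begin{proof}
The group $G$ has finite index in $\SL(n+1,\cO)$. By Theorem~\ref{thm:arith}, there are finitely many states $a=(q,S)$, and compact sets $D_a\subset C_q$, such that every point of $Y$ has a $(G\times\R_{>0})$-translate of the form $[a,y,\delta']$ with $y\in D_a$.

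Fix $a$ and $x\in D_a$. If $y$ is close to $x$, then $[a,y,\delta']$ lies in the chart centered at $[a,x,\delta]$, where $\delta(i,m)$ is the sign of $m(y)$ if this is nonzero, and $\delta'(i,m)$ otherwise. There are finitely many possibilities for $\delta$. By compactness of the sets $D_a$, all the points $[a,y,\delta']$ as above lie in a compact subset of $Y$. This proves cocompactness.

A compact subset of $Y$ is covered by finitely many charts. So the triples representing its points involve only finitely many forms $q$, and for each of these, $x$ stays in a compact subset of $C_q$. Suppose that $g\in G$ takes one such triple to another, up to scaling. Then $g$ is an isometry from some $|\cdot|_{q,x}$ to some $|\cdot|_{q',x'}$, and $g^\tau$ is an isometry from $q^\tau$ to $(q')^\tau$. Both $g$ and $g^\tau$ are therefore bounded, which leaves finitely many possibilities for $g$.
\end{proof}

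\section{Convexity and convergence}\label{sec:convex}

Put $\varphi=\sqrt{-F}$ and $u=-\log\varphi$. A \emph{segment} in $Y$ is a path whose image under $\dev$ has constant velocity. Each representative $((q,S),x,\delta)$ of a point $p\in Y$ defines a \emph{local norm} at $p$, namely
\[
\|v\|=\frac{|v|_{q,x}}{\varphi(p)} .
\]
The collection of local norms is invariant under $G\times\R_{>0}$. Over a compact subset of $Y$, the local norms are uniformly comparable to a fixed norm on $V$.

By \eqref{eq:F}, a segment is divided by a locally finite set of points into intervals, on each of which a single state represents all of its points. By Lemma~\ref{lem:lorentz}(d), on each interval we have
\begin{equation}\label{eq:hessian}
\varphi''\le0,\qquad u''=\|v\|^2,
\end{equation}
where $v$ is the velocity and $\|\cdot\|$ is a local norm. Since $\varphi$ and $u$ are $C^1$, it follows that $\varphi$ is concave and $u$ is strictly convex along every nonconstant segment.

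\subsection{Convexity}

\begin{lem}\label{lem:barrier}
Let $T<\infty$. A segment $[0,T)\to Y$ along which $u$ is bounded above extends to a segment $[0,T]\to Y$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:compact}, there is $r>0$ with the following property. If a vector $v'$ has norm less than $r$ for some local norm at $p$, then there is a segment $[0,1]\to Y$ starting at $p$ with velocity $v'$.

Suppose that the given segment has velocity $v$ and does not extend. Then $(T-t)\|v\|\ge r$ at each time $t$. By \eqref{eq:hessian}, $u''\ge r^2/(T-t)^2$ outside a discrete set of times. Integrating twice shows that $u\to+\infty$ as $t\to T$.
\end{proof}

\begin{prop}\label{prop:convex}
The map $\dev$ takes each component of $Y$ homeomorphically onto an open convex cone containing no affine line.
\end{prop}

\begin{proof}
Fix $p\in Y$, and let $E$ be the set of endpoints of segments $[0,1]\to Y$ starting at $p$. Since $\dev$ is a local homeomorphism and $Y$ is Hausdorff, such a segment is determined by its velocity, persists under small changes of the velocity, and varies continuously with it. In particular $E$ is open.

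Suppose that $p_j\in E$ and $p_j\to p'$. By convexity, $u$ has a common upper bound on the segments from $p$ to $p_j$. Lift the straight path from $\dev(p)$ to $\dev(p')$ as far as possible, starting at $p$. By continuity, the same bound holds along this lift, so by Lemma~\ref{lem:barrier} the whole path lifts. The endpoint of the lift is $\lim p_j=p'$. Thus $E$ is closed.

Any two points of a component are therefore joined by a segment. So $\dev$ is injective on the component, with convex open image. The image is a cone, since components are invariant under $\R_{>0}$. On an affine line in the image, the positive concave function $\varphi$ would be constant, contradicting the strict convexity of $u$.
\end{proof}

\subsection{Convergence}

Choose an affine hyperplane $A\subset V$ which meets every ray of $C$, and meets $C$ in a bounded set. We identify $\Omega_\infty$ with a subset of $A$. It is convex, since it is the set where the concave function $\sqrt{-q_\emptyset}$ exceeds the convex function $(\sum_i\max(\ell_i,0)^2)^{1/2}$. As $F_\infty\ge q_\emptyset$, the function $F_\infty$ vanishes on $\partial\Omega_\infty$.

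For $x\in\Omega_\infty$, put $S(x)=\{i:\ell_i(x)>0\}$. Then $q_{S(x)}(x)=F_\infty(x)<0$, so $a(x)=(q_{S(x)},S(x))$ is a state.

\begin{lem}\label{lem:section}
Let $D\subset\Omega_\infty$ be compact. If $N$ is large enough, then
\[
s(x)=[a(x),x,-1]
\]
is a continuous section of $\dev$ over $D$, and $F\circ s=F_\infty$. Here $-1$ denotes the constant sign function.
\end{lem}

\begin{proof}
For $x\in D$, the norms $|\cdot|_{q_{S(x)},x}$ are uniformly comparable to a fixed norm, because $q_{S(x)}(x)$ is bounded away from zero. If $(i,m)\in\walls(a(x),x)$, then Lemma~\ref{lem:estimates}(1) bounds $m$ and $m^\tau$ independently of $x$ and $N$. Since $m\equiv\ell_i\pmod N$, we get $m=\ell_i$ for large $N$. Conversely, $(i,\ell_i)$ is a wall of $a(x)$ whenever $\ell_i(x)=0$. Hence
\[
\walls(a(x),x)=\{(i,\ell_i):\ell_i(x)=0\}.
\]
For $y$ close to $x$, the state $a(y)$ is obtained from $a(x)$ by crossing those of these walls for which $\ell_i(y)>0$. So $s$ agrees near $x$ with the chart centered at $s(x)$. The equality $F\circ s=F_\infty$ holds by definition.
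\end{proof}

Fix $o\in\Omega_\infty$. Let $Y_N$ be the component of $Y$ containing $[a(o),o,-1]$, and let $\Gamma_N$ be its stabilizer in $G$. We identify $Y_N$ with the cone $\cC_N=\dev(Y_N)$, and let $\Omega_N$ be the projectivization of this cone.

\begin{prop}\label{prop:converge}
The domain $\Omega_N$ is properly convex and is divided by $\Gamma_N$. As $N\to\infty$, it converges to $\Omega_\infty$.
\end{prop}

\begin{proof}
Proper convexity follows from Proposition~\ref{prop:convex}. The components of $Y$ are open and are permuted by $G$. So by Proposition~\ref{prop:compact}, the group $\Gamma_N$ acts properly discontinuously and cocompactly on $\Omega_N$. In particular it is discrete in $\SL(n+1,\R)$.

For $0<\lambda<1$, let $D_\lambda=o+\lambda(\overline{\Omega_\infty}-o)$, a compact convex subset of $\Omega_\infty$. Let $\theta_\lambda$ be the maximum of $\sqrt{F_\infty/F_\infty(o)}$ on $\partial D_\lambda$. Then $\theta_\lambda\to0$ as $\lambda\to1$. Fix $\lambda$ with $\theta_\lambda<1$. For large $N$, Lemma~\ref{lem:section} shows that $D_\lambda\subset\cC_N$, and that $\varphi\le\theta_\lambda\varphi(o)$ on $\partial D_\lambda$. Since $\varphi$ is positive and concave along each ray from $o$ in $\cC_N\cap A$,
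\[
D_\lambda\ \subset\ \cC_N\cap A\ \subset\ o+\frac{1}{1-\theta_\lambda}(D_\lambda-o).
\]
An open convex cone which meets $A$ in a nonempty bounded set is the cone over that set. So these inclusions locate $\Omega_N$, and letting $\lambda\to1$ proves convergence.
\end{proof}

\section{Strict convexity}\label{sec:strict}

Call a segment in $\cC_N$ \emph{generic} if it is not contained in the kernel of any nonzero integral linear form. A \emph{crossing} of a generic segment $x(t)$ is a pair $(t,w)$, where $w$ is a wall through $x(t)$ of a state representing that point.

Crossings occur at a discrete set of times, and between these times the state is constant. At a crossing time $t$, the state changes from $a$ to $a^{\walls(a,x(t))}$, as one sees in a chart. The \emph{length} of the segment is the sum of the hyperbolic lengths of the pieces between crossings, each measured in its own state.

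\subsection{Crossings are rare}

With the constants of Lemma~\ref{lem:estimates}, put
\[
R_N=\log\frac{cN^2}{4B^2\kappa^{2k}} .
\]
This tends to infinity with $N$, and we assume that it is positive.

\begin{lem}\label{lem:rare}
A compact generic segment of length $L$ has at most $k(1+L/R_N)$ crossings.
\end{lem}

\begin{proof}
It suffices to show that a segment with more than $k$ crossings has length at least $R_N$. Such a segment has two crossings $(t,(i,m))$ and $(t',(i,m'))$ of the same color. Their times differ by Lemma~\ref{lem:angles}, say $t<t'$. Choose such a pair with $t'-t$ minimal. Then there are at most $k$ crossings at times strictly between $t$ and $t'$. Also $m\ne m'$, since the segment is generic.

Let $L'$ be the length between times $t$ and $t'$. Let $q$ be the form of the state just before time $t'$, and put $x=x(t')$. Apply Lemma~\ref{lem:estimates}(1) to $m$ at $x(t)$, in the state just after time $t$. Then follow the segment, using Lemma~\ref{lem:lorentz}(b) between crossings and Lemma~\ref{lem:estimates}(2) at crossings. We obtain
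\[
|m|_{q,x}\le B\kappa^ke^{L'},\qquad |m|_{q,\tau}\le B\kappa^k .
\]
Both norms of $m'$ are at most $B$. On the other hand, $(m-m')/N$ is integral and nonzero. So Lemma~\ref{lem:estimates}(3) gives
\[
cN^2\le|m-m'|_{q,x}\,|m-m'|_{q,\tau}\le4B^2\kappa^{2k}e^{L'},
\]
that is, $L'\ge R_N$.
\end{proof}

We also need a bound on length which does not depend on $N$.

\begin{lem}\label{lem:length}
Let $x(t)=\eta+t\xi$, for $t>0$, be a generic segment in $\cC_N$. For $T\ge1$, its length between times $1$ and $T$ is at most $1+\frac12\log T$.
\end{lem}

\begin{proof}
The function $\varphi(t)=\varphi(x(t))$ is positive, concave and $C^1$ on $(0,\infty)$. So $y=t\varphi'/\varphi$ is continuous and takes values in $[0,1]$. Use $\rho=\log t$ as a parameter, and let $z$ be the hyperbolic speed with respect to $\rho$. Between crossings, Lemma~\ref{lem:lorentz}(d) gives
\[
z^2=-\frac{t^2\varphi''}{\varphi}=y-y^2-\frac{dy}{d\rho}\le\frac14-\frac{dy}{d\rho}.
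\]
Hence $z\le z^2+\frac14\le\frac12-dy/d\rho$. Now integrate from $\rho=0$ to $\rho=\log T$.
\end{proof}

\subsection{Excluding segments in the boundary}

The idea is to find a quantity which changes only at crossings, but which would have to decay quickly along a ray aimed at a boundary segment.

\begin{prop}\label{prop:strict}
If $R_N>6k\log\kappa$, then $\Omega_N$ is strictly convex.
\end{prop}

\begin{proof}
Suppose not. Then there are linearly independent vectors $\xi,v$ such that $\xi$ and $\xi\pm v$ lie in $\partial\cC_N$. Choose a point $x_1\in\cC_N$ at which no nonzero integral linear form vanishes. The plane spanned by $x_1$ and $\xi$ meets $\overline{\cC_N}$ in the cone generated by $\xi$ and a second boundary vector $\eta$. Scale $\eta$ so that the ray
\[
x(t)=\eta+t\xi,\qquad t>0,
\]
passes through $x_1$. This ray is a generic segment. The vectors $\eta,\xi,v$ are linearly independent, because $\xi$ spans an extreme ray of the two-dimensional cone.

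If $t$ is not a crossing time, let $q$ be the form of the state at $x=x(t)$, and put
\[
h(t)=\frac{|\eta\wedge\xi\wedge v|^2_{q,x}}{|\eta\wedge\xi|^3_{q,x}}
=\frac{\|x\wedge\xi\wedge v\|^2}{\|x\wedge\xi\|^3},
\]
where $\|\cdot\|$ is the local norm at $x$. The two expressions agree because the powers of $\varphi$ cancel. We bound $h(t)$ from both sides as $t\to\infty$. The constants implicit in $\lesssim$ and $\gtrsim$ may depend on everything except $t$.

\emph{Lower bound.} By Lemma~\ref{lem:lorentz}(c), $h$ is constant between crossings. By Lemma~\ref{lem:estimates}(2), each crossing changes it by a factor at most $(\kappa^3)^2(\kappa^2)^3=\kappa^{12}$. By Lemmas~\ref{lem:rare} and~\ref{lem:length}, the number of crossings in $[1,t]$ is at most $\frac{k}{2R_N}\log t+O(1)$. Therefore
\begin{equation}\label{eq:lower}
h(t)\gtrsim t^{-6k\log\kappa/R_N}.
\end{equation}

\emph{Upper bound.} For $x\in\cC_N$, consider the norm
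\[
\nu_x(v')=\inf\{\lambda>0:\lambda x\pm v'\in\overline{\cC_N}\}.
\]
This family of norms is continuous in $x$ and invariant under $\Gamma_N\times\R_{>0}$. By cocompactness, it is uniformly comparable to the local norms.

Take $x=x(t)$. The vectors $x/t\pm\xi$ and $x/t\pm v$ lie in $\overline{\cC_N}$, so $\nu_x(\xi)\le1/t$ and $\nu_x(v)\le1/t$. As $\|x\|=1$, we get
\[
\|x\wedge\xi\wedge v\|\lesssim t^{-2}.
\]
Next let $\mu\in\R$, and suppose that both vectors $\lambda x\pm(\xi-\mu x)$ lie in $\overline{\cC_N}$. Their coordinates in the basis $\eta,\xi$ are then nonnegative. This gives $\lambda-\mu\ge0$ and $\lambda+\mu\ge1/t$. Hence $\nu_x(\xi-\mu x)\ge1/(2t)$ for every $\mu$, and so
\[
\|x\wedge\xi\|=\min_\mu\|\xi-\mu x\|\gtrsim t^{-1}.
\]
Together these estimates give $h(t)\lesssim t^{-1}$, which contradicts \eqref{eq:lower}.
\end{proof}

\section{Proofs of the main results}

\subsection{Cubulation}\label{sec:cubulation}

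We use three known facts.
\begin{enumerate}[label=(\roman*)]
\item The stabilizer in $\SL(n+1,\cO)$ of an admissible form is cubulated \cite{BHW}.
\item A quasiconvex subgroup of a cubulated hyperbolic group is cubulated \cite{Hag}.
\item If a hyperbolic group is the fundamental group of a finite graph of groups with quasiconvex edge groups and cubulated vertex groups, then it is cubulated. This follows from Wise's quasiconvex hierarchy theorem \cite{Wise}, together with Agol's theorem \cite{Agol} that cubulated hyperbolic groups are virtually special.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:bending}]
By Propositions~\ref{prop:converge} and~\ref{prop:strict}, it only remains to show that $\Gamma_N$ is cubulated for large $N$. It is hyperbolic by Theorem~\ref{thm:benoist}.

Fix a pair $(i,m)$, and consider the set of points $[a,x,\delta]\in\cC_N$ with $(i,m)\in\walls(a,x)$. The description of the charts shows that this set is open and closed in $\cC_N\cap\ker m$. So it is empty or the whole hyperplane section. We obtain a locally finite $\Gamma_N$-invariant family of colored hyperplane sections of $\Omega_N$. Sections of the same color are disjoint, by Lemma~\ref{lem:angles}.

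For $0\le j\le k$, a \emph{$j$-region} is a component of the complement in $\Omega_N$ of the sections of colors at most $j$. The closures of the $j$-regions in $\Omega_N$ form a locally finite invariant family of convex sets. So the stabilizer of each of them acts cocompactly on it, and is quasiconvex in $\Gamma_N$. The same holds for the nonempty intersections of $(j-1)$-regions with sections of color $j$.

These intersections cut a $(j-1)$-region into $j$-regions in the pattern of a tree. Thus the stabilizer of a $(j-1)$-region splits as a finite graph of groups with quasiconvex edge groups, whose vertex groups are stabilizers of $j$-regions.

Over a $k$-region, $F$ is a single admissible form $q$. The stabilizer of the region preserves $q$ and acts cocompactly on a convex subset of the hyperbolic space of $q$. It is therefore cubulated by (i) and (ii). By (iii) and downward induction on $j$, the stabilizer $\Gamma_N$ of the unique $0$-region is cubulated.
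\end{proof}

\subsection{Density}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Some rational hyperplane misses $\overline\Omega$. After applying an element of $\SL(n+1,\Z)$, we may assume that it is $\{x_0=0\}$, and work in the chart $\{x_0=1\}$. Rational polytopes are dense among bounded convex domains. So we may assume that
\[
\Omega=\{\lambda_1<0,\dots,\lambda_k<0\},
\]
where the $\lambda_i$ are nonzero linear forms with integer coefficients.

Choose a positive integer $b$ so large that the admissible form
\[
q_\emptyset=x_1^2+\dots+x_n^2-b\sqrt2\,x_0^2
\]
is negative on $\overline\Omega$. For a positive integer $t$, apply Theorem~\ref{thm:bending} with $\ell_i=t\lambda_i$. The resulting domain $\Omega_\infty$ contains $\Omega$, and each of its points satisfies $\lambda_i\le(b\sqrt2)^{1/2}/t$ for all $i$. So $\Omega_\infty\to\Omega$ as $t\to\infty$.

Taking first $t$ and then $N$ large, we find strictly convex domains $\Omega_N$ arbitrarily close to $\Omega$, divided by torsion-free cubulated subgroups of $\SL(n+1,\cO)$. A polytope of dimension at least two is not a limit of ellipsoids, so we may assume that $\Omega_N$ is not an ellipsoid. The remaining assertions follow from Theorem~\ref{thm:benoist}.
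\end{proof}

\subsection{A manifold with every local geometry}

The next lemma is a version of the classical fact that some convex domains have dense projective orbit. We include a proof.

\begin{lem}\label{lem:orbit}
Let $U_1,\dots,U_r$ be nonempty open subsets of the space of properly convex domains. Some properly convex domain has a projective translate in every $U_j$.
\end{lem}

\begin{proof}
Let $\mathbb B$ be the open unit ball in an affine chart. After replacing $U_j$ by a projective translate, we may assume that it contains a polytope lying in $\mathbb B$, with a vertex $\zeta_j\in\partial\mathbb B$. Push the facets slightly outward and intersect with $\mathbb B$. This gives a domain $Q_j\in U_j$ such that the closure $E_j$ of $\mathbb B\smallsetminus Q_j$ does not contain $\zeta_j$.

Choose distinct points $\xi_j\in\partial\mathbb B$ with $\xi_j\ne\zeta_j$. Let $g_{j,t}$ be the hyperbolic translation of $\mathbb B$ of length $t$, with repelling point $\zeta_j$ and attracting point $\xi_j$. Put $\Omega_t=\bigcap_jg_{j,t}Q_j$.

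As $t\to\infty$, the set $g_{i,t}E_i$ shrinks to $\xi_i$. So for $i\ne j$, the set $g_{j,t}^{-1}g_{i,t}E_i$ shrinks to $\zeta_j$. Therefore $g_{j,t}^{-1}\Omega_t\to Q_j$ for each $j$, and $\Omega_t$ has the required property for large $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
By Theorem~\ref{thm:benzecri} and the continuity of the Hilbert norm, there are finitely many nonempty open sets of domains $U_1,\dots,U_r$ with the following property. For every pair $(\Omega,p)$, there are an index $j$ and a projective transformation $g$ such that, for every $\Omega'\in U_j$, the map $g$ takes $B_\Omega(p,R)$ into $\Omega'$ and distorts Hilbert norms there by a factor at most $1+\eps$.

The domains having a translate in every $U_j$ form an open set, which is nonempty by Lemma~\ref{lem:orbit}. By Theorem~\ref{thm:dense}, it contains a strictly convex domain $\Omega'$ divided by a torsion-free group $\Gamma$. Each ball $B_\Omega(p,R)$ then embeds projectively, with the required distortion, in a Hilbert ball of radius $(1+\eps)R$ in $\Omega'$.

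Only finitely many conjugacy classes in $\Gamma$ move some point of $\Omega'$ a distance at most $2(1+\eps)R$. The finitely generated linear group $\Gamma$ is residually finite, so some finite-index normal subgroup $\Gamma'$ avoids all the nontrivial ones. Every ball of radius $(1+\eps)R$ in $\Omega'$ embeds in $M=\Omega'/\Gamma'$, which is the required manifold.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem{BDL} S.~Ballas, J.~Danciger and G.-S.~Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. 22 (2018), 1593--1646.

\bibitem{Ben00} Y.~Benoist, \emph{Automorphismes des c\^ones convexes}, Invent. Math. 141 (2000), 149--193.

\bibitem{Ben04} Y.~Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., Mumbai, 2004, 339--374.

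\bibitem{Ben06a} Y.~Benoist, \emph{Convexes divisibles IV: structure du bord en dimension 3}, Invent. Math. 164 (2006), 249--278.

\bibitem{Ben06b} Y.~Benoist, \emph{Convexes hyperboliques et quasiisom\'etries}, Geom. Dedicata 122 (2006), 109--134.

\bibitem{Benz} J.-P.~Benz\'ecri, \emph{Sur les vari\'et\'es localement affines et localement projectives}, Bull. Soc. Math. France 88 (1960), 229--332.

\bibitem{BHW} N.~Bergeron, F.~Haglund and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

\bibitem{BV} P.-L.~Blayac and G.~Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv:2302.07177.

\bibitem{BHC} A.~Borel and Harish-Chandra, \emph{Arithmetic subgroups of algebraic groups}, Ann. of Math. 75 (1962), 485--535.

\bibitem{CLM} S.~Choi, G.-S.~Lee and L.~Marquis, \emph{Convex projective generalized Dehn filling}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 217--266.

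\bibitem{CLTh} D.~Cooper, D.~Long and M.~Thistlethwaite, \emph{Flexing closed hyperbolic manifolds}, Geom. Topol. 11 (2007), 2413--2440.

\bibitem{CLTi} D.~Cooper, D.~Long and S.~Tillmann, \emph{Deforming convex projective manifolds}, Geom. Topol. 22 (2018), 1349--1404.

\bibitem{DFWZ} S.~Douba, B.~Fl\'echelles, T.~Weisman and F.~Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem{Gol} W.~M.~Goldman, \emph{Convex real projective structures on compact surfaces}, J. Differential Geom. 31 (1990), 791--845.

\bibitem{GPS} M.~Gromov and I.~Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988), 93--103.

\bibitem{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.

\bibitem{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

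\bibitem{Hag} F.~Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008), 167--209.

\bibitem{JM} D.~Johnson and J.~J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 48--106.

\bibitem{KV} V.~G.~Kac and \`E.~B.~Vinberg, \emph{Quasi-homogeneous cones}, Mat. Zametki 1 (1967), 347--354.

\bibitem{Kap} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007), 1777--1830.

\bibitem{Kos} J.-L.~Koszul, \emph{D\'eformations de connexions localement plates}, Ann. Inst. Fourier 18 (1968), 103--114.

\bibitem{Mil} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976), 235--247.

\bibitem{MR} J.~J.~Millson and M.~S.~Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981), 103--123.

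\bibitem{MT} G.~D.~Mostow and T.~Tamagawa, \emph{On the compactness of arithmetically defined homogeneous spaces}, Ann. of Math. 76 (1962), 446--463.

\bibitem{Wise} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
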